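\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fp}{\mathfrak{p}}

\newtheorem{thm}{Theorem}
\newtheorem*{thms}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Closed Points on Intersections of Two Quadrics]{On the Degrees of
Closed Points \\ on Intersections of Two Quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth intersection of two quadrics over a field $K$. The
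index of $X$ divides $4$, and by the theorem of Amer and Brumer it is $1$
only if $X$ has a rational point. If the index is $2$ then $X$ has a
closed point whose degree is twice an odd number, and the boundedness
problem for zero-cycles asks whether this degree can be bounded in terms
of the dimension. We show that it cannot. For every $n \geq 15$ we
construct a single $X \subset \PP^n$, in characteristic $0$, for which
every twice odd number occurs as the least such degree over a suitable
extension of the ground field. Thus $\CH_0(X)$ is unbounded in the sense
of Voisin. We prove the same for two projective homogeneous varieties: a
product of two quadrics, and the variety of lines on a quadric.

The proof uses reduction to quadrics that are geometrically double
hyperplanes, over an imperfect field of characteristic $2$. Their
intersection has a stratum of lowest multiplicity, and we show that this
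stratum can be prescribed at will. As a result, for any smooth projective
variety $V$ in characteristic $2$ with a projective lift to characteristic
$0$, the group $\CH_0(V)/2$ is a quotient of the Chow group of zero-cycles
of a smooth intersection of two quadrics.
\end{abstract}
\maketitle

\section{Introduction}

A quadric with a point of odd degree has a rational point. This is
Springer's Theorem, and by the work of Amer and Brumer it remains true for
an intersection of two quadrics; see \cite[Section 18]{EKM}. Recall that
the {\em index} of a variety is the greatest common divisor of the degrees
of its closed points. A quadric has index $1$ or $2$, and in both cases it
has a closed point whose degree is equal to the index. An intersection of
two quadrics has index $1$, $2$ or $4$. The first case is settled by the
Amer--Brumer Theorem and the last by taking a plane section. The subject
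of this paper is the middle case.

Let $X \subset \PP^n$ be a smooth complete intersection of two quadrics
over a field $K$. For an extension $L/K$ put
\[
d(X,L):=\inf\{\deg P : \text{$P$ is a closed point of $X_L$ and
$4 \nmid \deg P$}\}.
\]
If $X_L$ has index $2$ then $d(X,L)$ is twice an odd number. Creutz and
Viray \cite{CV1} showed that over a number field the index divides $2$
when $n \geq 4$. They later found surfaces over $\Q$ of index $2$ with no
quadratic points \cite{CV2}, so $d(X,L)$ need not be $2$. One may still
hope that it is bounded in terms of $n$.

Bounds of this kind go back to Coray \cite{Co}, who proved that a smooth
cubic surface of index $1$ over a perfect field has a point of degree $1$,
$4$ or $10$. Colliot-Th\'el\`ene \cite{CT} obtained similar results for
other geometrically rational surfaces. For cubic surfaces the degrees $10$
and $4$ have since been eliminated by Voisin \cite{V1} and by Alexeev and
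Schreieder \cite{AS}. Following Voisin \cite{V2}, we say that a smooth
projective variety $X/K$ has {\em bounded} $\CH_0$ if there is an integer
$N$ such that, for every extension $L/K$, every zero-cycle on $X_L$ of
degree at least $N$ is rationally equivalent to an effective one. She
showed that some Fano hypersurfaces have unbounded $\CH_0$, and that the
least odd degree of a point on a quartic threefold admits no bound. To our
knowledge the problem has remained open for intersections of two quadrics,
which are geometrically rational. We give a negative answer.

\begin{thm}\label{thm:main}
Let $n \geq 15$. There is a finitely generated field $K$ of characteristic
$0$ and a smooth complete intersection of two quadrics
$X \subset \PP^n_K$ with the following property. For every odd $m \geq 1$
there is a finitely generated extension $K_m/K$ over which $X$ has index
$2$ and
\[
d(X,K_m)=2m.
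\]
In particular, $X$ has unbounded $\CH_0$.
\end{thm}

Note that $X$ does not depend on $m$, and that $\CH_0(X_{K_m})$ is not
even generated by the closed points of degree less than $2m$. We have no
reason to think that $15$ is optimal, and our construction says nothing
about smaller values of $n$.

The boundedness problem is also natural for projective homogeneous
varieties. Parimala \cite{Pa} showed that such a variety can have index
$1$ without having a rational point. Our second theorem shows that on a
fixed projective homogeneous variety the index cannot be computed from
points of bounded degree.

\begin{thm}\label{thm:forms}
There is a finitely generated field $K$ of characteristic $0$ and
non-degenerate quadratic forms $Q$, $Q^\prime$ over $K$, of dimensions
$16$ and $5$, with the following property. For every odd $m \geq 1$ there
is a finitely generated extension $K_m/K$ such that
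\begin{enumerate}
\item[(a)] $Q$ and $Q^\prime$ are both isotropic over some extension of
$K_m$ of degree $2m$;
\item[(b)] if $Q \perp Q^\prime$ has Witt index at least $2$ over an
extension of $K_m$ of degree $d$, where $4 \nmid d$, then $d$ is even and
$d \geq 2m$.
\end{enumerate}
In particular, the product of the quadrics $Q=0$ and $Q^\prime=0$, and the
variety of lines on the quadric $Q \perp Q^\prime=0$, have unbounded
$\CH_0$.
\end{thm}

Both theorems come from a construction that transfers questions about
zero-cycles on an arbitrary variety to an intersection of two quadrics.

\begin{thm}\label{thm:chow}
Let $R$ be a discrete valuation ring whose fraction field has
characteristic $0$ and whose residue field has characteristic $2$. Let
$\cV$ be a smooth projective $R$-scheme of pure relative dimension, with
special fibre $V$. There is a smooth complete intersection of two quadrics
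$X$, over a purely transcendental extension of $\Frac R$, all of whose
closed points have even degree, and a homomorphism
\[
\rho : \CH_0(X) \rightarrow \CH_0(V)/2, \qquad
\deg \rho(z) \equiv \tfrac{1}{2}\deg z \pmod{2}.
\]
If $R$ is Henselian then $\rho$ is surjective.
\end{thm}

Reduction to characteristic $2$ was applied to Fano hypersurfaces by
Koll\'ar \cite{Ko} and Totaro \cite{To}, who exploited differential forms
on the special fibre. Our special fibre is of a different kind. It is
defined by quasilinear quadratic forms (see for example \cite{HL}), so it
is geometrically a thickened linear space, and all the information lies in
the multiplicities of its subvarieties. To deduce Theorems~\ref{thm:main}
and~\ref{thm:forms} we need a variety $V$ in characteristic $2$ on which
the least odd degree of a point is unbounded. Here we follow the strategy
of Voisin \cite{V2}: adjoin a generic point of degree $m$, and play a
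parity constraint on correspondences against the argument of Mumford
\cite{Mu}. We use the latter in a cohomological form, as Bloch
\cite[Lecture 1]{Bl} does, and we obtain the parity constraint from the
Frobenius endomorphism.

Here is an outline of the paper. Section~\ref{sec:alg} recalls what we
need about inseparable extensions and specialization. In
Section~\ref{sec:pair} we attach a pair of quasilinear quadrics to a
linear section $V$ of a Segre variety, and in Section~\ref{sec:hom} we
construct the homomorphism $\rho$ on their intersection.
Section~\ref{sec:lift} lifts the pair to a smooth intersection in
characteristic $0$, and Theorem~\ref{thm:chow} is proved in
Section~\ref{sec:proofchow}. In Section~\ref{sec:quartic} we write down a
determinantal quartic surface, whose points of odd degree are studied in
Section~\ref{sec:odd}. Theorems~\ref{thm:main} and~\ref{thm:forms} are
proved in Sections~\ref{sec:proofmain} and~\ref{sec:proofforms}.

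\section{Some Algebra}\label{sec:alg}

The material of this section is standard. Let $L$ be a field of
characteristic $2$ and write $\Omega_L=\Omega^1_{L/\F_2}$. Elements of $L$
are $2$-independent if and only if their differentials are linearly
independent in $\Omega_L$; see \cite[Theorem 26.5]{Ma}. Hence, for
$u_1,\dots,u_N \in L$,
\begin{equation}\label{eqn:degree}
[L(\sqrt{u_1},\dots,\sqrt{u_N}):L]=2^e, \qquad
e=\dim_L \langle du_1,\dots,du_N \rangle.
\end{equation}

Now let $k$ be a field of characteristic $2$ and let $u_1,\dots,u_N$ be
indeterminates. Put
\[
\kappa=k(u_1,\dots,u_N), \qquad \kappa^*=k(\sqrt{u_1},\dots,\sqrt{u_N}).
\]
Both are purely transcendental over $k$. For a field $L \supseteq \kappa$
let $L^*=L\kappa^*$, and let $c(L)$ be the dimension of the space of
$L$-linear relations between $du_1,\dots,du_N$ in $\Omega_L$. We call
$c(L)$ the {\em corank} of $L$. The corank of an integral $\kappa$-variety
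is that of its function field.

\begin{lem}\label{lem:mult}
Let $D$ be an integral $\kappa$-variety with function field $L$. Then
$D_{\kappa^*}$ is irreducible, its reduced subscheme $D^*$ has function
field $L^*$, and
\[
[D_{\kappa^*}]=2^{c(L)}[D^*]
\]
as cycles. In particular, if $L/\kappa$ is finite then
$[L:\kappa]=2^{c(L)}[L^*:\kappa^*]$.
\end{lem}
\begin{proof}
As $\kappa^*/\kappa$ is purely inseparable, $L \otimes_\kappa \kappa^*$ is
a local ring with residue field $L^*$. Its dimension over $L$ is $2^N$,
and $[L^*:L]=2^{N-c(L)}$ by \eqref{eqn:degree}. Its length is therefore
$2^{c(L)}$.
\end{proof}

For a proper scheme over a discrete valuation ring there is a
specialization map from zero-cycles on the generic fibre to zero-cycles on
the special fibre. It preserves degrees, effectivity and rational
equivalence \cite[Section 20.3]{Fu}.

\begin{lem}\label{lem:transc}
Let $V$ be a proper $k$-scheme. Base change
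$\CH_0(V) \rightarrow \CH_0(V_{\kappa^*})$ is an isomorphism. If $V$ has a
point over an extension of $\kappa^*$ of odd degree $l$, then $V$ has a
closed point of odd degree at most $l$.
\end{lem}
\begin{proof}
Base change is surjective by localization and homotopy invariance. Setting
the variables $\sqrt{u_i}$ equal to $0$ one at a time gives a left
inverse. The same specialization turns an effective zero-cycle of degree
$l$ on $V_{\kappa^*}$ into one on $V$, and if $l$ is odd then some point
in its support has odd degree.
\end{proof}

\section{A Pair of Quasilinear Quadrics}\label{sec:pair}

For the moment let $R$ be a field or a discrete valuation ring. Let
$\Lambda$ be a direct summand of the $R$-module of $a \times b$ matrices,
and let $V_\Lambda \subset \PP(\Lambda)$ be the subscheme defined by the
$2 \times 2$ minors. Thus $V_\Lambda$ is the subscheme of
$\PP^{a-1} \times \PP^{b-1}$ cut out by the bilinear forms that correspond
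to the linear equations of $\Lambda$.

Let $s_1,\dots,s_a$, $s^\prime_1,\dots,s^\prime_a$, $t_1,\dots,t_b$ be
indeterminates. We consider pairs $(M,y)$, where $M=(M_{ij})$ belongs to
$\Lambda$ and $y$ is a column vector of length $a$. These are the points
of a projective space $\PP^n$ with
\[
n=\rank \Lambda+a-1.
\]
Appending a zero row to all the matrices in $\Lambda$ increases $n$ by $1$
and does not change $V_\Lambda$. Define quadratic forms
\begin{equation}\label{eqn:forms}
\phi_i=y_i^2-\sum_{j=1}^b t_j M_{ij}^2, \qquad
F_1=\sum_{i=1}^a s_i \phi_i, \qquad F_2=\sum_{i=1}^a s^\prime_i \phi_i.
\end{equation}
Let $\Sigma \subset \PP^n$ be the subscheme over $R[s,s^\prime,t]$ defined
by $\phi_1,\dots,\phi_a$ and the $2 \times 2$ minors of the augmented
matrix $(M \mid y)$.

\begin{lem}\label{lem:cover}
The map $(M,y) \mapsto M$ is a finite flat morphism
$\pi : \Sigma \rightarrow V_\Lambda$ of degree $2$ over $R[s,s^\prime,t]$.
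If $\lambda_1,\dots,\lambda_b$ are the coordinates on $\PP^{b-1}$, then it
is the double cover
\[
w^2=t_1\lambda_1^2+\cdots+t_b\lambda_b^2.
\]
\end{lem}
\begin{proof}
If $M=0$ and the $\phi_i$ vanish then $y=0$. Thus $\Sigma$ is covered by
the charts $M_{ij}=1$. On such a chart the vanishing of the minors says
that $M=v\lambda^{\mathrm{T}}$ and $y=wv$, where $v$ is the $j$-th column
of $M$, $\lambda$ is its $i$-th row, and $w=y_i$. Then
$\phi_h=v_h^2(w^2-\sum_r t_r\lambda_r^2)$ for all $h$, and $v_i=1$.
\end{proof}

For the rest of this section and the next, $R=k$ is a field of
characteristic $2$ and $V=V_\Lambda$. We use the notation of
Section~\ref{sec:alg}, taking the $s_i$, $s_i^\prime$, $t_j$ as the
variables $u_1,\dots,u_N$. Let
\[
X_0 \subset \PP^n_\kappa, \qquad X_0 : F_1=F_2=0.
\]

\begin{lem}\label{lem:rank}
Let $L \supseteq \kappa$ be a field, and let $(M,y) \neq 0$ be a common
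zero of $\phi_1,\dots,\phi_a$ over $L$. Then
\[
1 \leq \rank M \leq b-\dim_L \langle dt_1,\dots,dt_b \rangle \leq c(L).
\]
If $\rank M=1$ then $(M,y) \in \Sigma(L)$.
\end{lem}
\begin{proof}
We have already seen that $M \neq 0$. Differentiating the equation
$\phi_i(M,y)=0$ gives $\sum_j M_{ij}^2\, dt_j=0$ in $\Omega_L$. So each
row of the matrix $(M_{ij}^2)$ is a relation between the $dt_j$, and this
matrix has the same rank as $M$. This proves the inequalities. If
$M=v\lambda^{\mathrm{T}}$ then $y_i^2=v_i^2\sum_j t_j\lambda_j^2$ for all
$i$. Hence $(y_iv_h-y_hv_i)^2=0$, and $(M \mid y)$ has rank $1$.
\end{proof}

The following lemma is the heart of the construction.

\begin{lem}\label{lem:key}
Let $L \supseteq \kappa$ be a field and let $P \in X_0(L)$. Then
$c(L) \geq 1$. If $c(L)=1$ then $P \in \Sigma(L)$.
\end{lem}
\begin{proof}
Write $P=(M,y)$. Differentiating $F_1(M,y)=F_2(M,y)=0$ we obtain
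\begin{align*}
\sum_i \phi_i(M,y)\, ds_i+\sum_j \Big(\sum_i s_i M_{ij}^2\Big) dt_j&=0,\\
\sum_i \phi_i(M,y)\, ds^\prime_i
 +\sum_j \Big(\sum_i s^\prime_i M_{ij}^2\Big) dt_j&=0.
\end{align*}
Suppose that $\phi_i(M,y) \neq 0$ for some $i$. The first relation then
involves $ds_i$ but not $ds_i^\prime$, and the second involves
$ds_i^\prime$ but not $ds_i$. They are independent, so $c(L) \geq 2$. If
all the $\phi_i(M,y)$ vanish we apply Lemma~\ref{lem:rank}.
\end{proof}

\section{A Homomorphism for $\CH_0(X_0)$}\label{sec:hom}

We identify $\CH_0(V)$ with $\CH_0(V_{\kappa^*})$ by
Lemma~\ref{lem:transc}.

\begin{prop}\label{prop:hom}
Every closed point of $X_0$ has even degree. There is a homomorphism
$\rho_0 : \CH_0(X_0) \rightarrow \CH_0(V)/2$ such that
\begin{enumerate}
\item[(i)] $\deg \rho_0(z) \equiv \frac{1}{2}\deg z \pmod{2}$ for all $z$;
\item[(ii)] $\rho_0(\pi^*[P_\kappa])=[P]$ for every closed point $P$ of
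$V$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemmas~\ref{lem:mult} and~\ref{lem:key}, the base change to $\kappa^*$
of a closed point of $X_0$ is divisible by $2$ as a cycle. It is divisible
by $4$ if the point is not on $\Sigma$. Thus for any zero-cycle $z$ on
$X_0$ the cycle $\frac{1}{2}z_{\kappa^*}$ has integer coefficients, and
its reduction modulo $2$ is supported on $\Sigma_{\kappa^*}$. We define
\[
\rho_0(z)=\pi_*\big(\tfrac{1}{2}z_{\kappa^*} \bmod 2\big).
\]
Property (i) is clear, and (ii) holds because $\pi_*\pi^*$ is
multiplication by $2$ on cycles.

We must check that $\rho_0$ respects rational equivalence. Let
$D \subset X_0$ be an integral curve of corank $c$, and let $f$ be a
non-zero rational function on $D$. By Lemma~\ref{lem:mult} and
\cite[Section 1.7]{Fu},
\[
(\dv_D f)_{\kappa^*}=2^c \dv_{D^*} f.
\]
If $c \geq 2$ then half of this cycle vanishes modulo $2$. Otherwise
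Lemma~\ref{lem:key}, applied to the generic point of $D$, shows that $c=1$
and $D \subset \Sigma$. Then $\rho_0(\dv_D f)=\pi_*\dv_{D^*}f$, which is
rationally equivalent to zero.
\end{proof}

We shall also need the corresponding statement for effective cycles.

\begin{lem}\label{lem:effective}
Suppose $X_0$ has an effective zero-cycle of degree $d$, where
$4 \nmid d$. Then $V$ has a closed point of odd degree at most $d/2$.
\end{lem}
\begin{proof}
Some point in the support has a residue field $L$ with $[L:\kappa] \leq d$
and $4 \nmid [L:\kappa]$. By Lemma~\ref{lem:mult} we have $c(L) \leq 1$.
By Lemma~\ref{lem:key} we have $c(L)=1$ and $V(L) \neq \emptyset$. Hence
$[L^*:\kappa^*]=\frac{1}{2}[L:\kappa]$ is odd, and Lemma~\ref{lem:transc}
applies.
\end{proof}

\section{Lifting to Characteristic Zero}\label{sec:lift}

In this section $R$ is a discrete valuation ring of characteristic $0$
with residue field $k$ of characteristic $2$. Let $\Lambda$ be as in
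Section~\ref{sec:pair}, and suppose that $\cV=V_\Lambda$ is smooth over
$R$ of pure relative dimension $e$. Let $A$ be the localization of
$R[s,s^\prime,t]$ at the prime generated by the maximal ideal of $R$. This
is a discrete valuation ring with residue field $\kappa$ and fraction
field
\[
K=(\Frac R)(s,s^\prime,t).
\]

\begin{lem}\label{lem:lift}
Suppose $n \geq 2e+2$. There are quadratic forms $Q_1$, $Q_2$ over $A$
such that
\begin{enumerate}
\item[(i)] $Q_1$, $Q_2$ vanish on $\Sigma_A$ and reduce to $F_1$, $F_2$
over $\kappa$;
\item[(ii)] over $K$, the form $Q_1$ is non-degenerate and $Q_1=Q_2=0$ is
a smooth complete intersection.
\end{enumerate}
\end{lem}
\begin{proof}
The branch divisor of $\Sigma_K \rightarrow \cV_K$ is the generic member
of a linear system without base points. As $K$ has characteristic $0$ this
divisor is smooth, and so is $\Sigma_K$.

Let $g_1,\dots,g_r$ be the quadratic forms that define $\Sigma$. We claim
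that a general pair $Q_1$, $Q_2$ in their $K$-span satisfies (ii). Away
from $\Sigma_K$, both $Q_1=0$ and $Q_1=Q_2=0$ are smooth of the expected
dimension by Bertini's Theorem. Along $\Sigma_K$ it is enough that the
images of $Q_1$ and $Q_2$ in the twisted conormal bundle $N^\vee(2)$ be
everywhere independent. This bundle has rank $n-e$ and is generated by the
$g_h$, so the pairs that are dependent at a given point have codimension
$n-e-1$. This exceeds $\dim \Sigma_K=e$, which proves the claim.

The pairs $Q_i=F_i+2\sum_h n_{ih}g_h$ with $n_{ih} \in \Z$ all satisfy
(i), and they are Zariski dense in the space of pairs. One of them
therefore satisfies (ii).
\end{proof}

We write $\cX \subset \PP^n_A$ for the scheme $Q_1=Q_2=0$, and $X$ for its
generic fibre. Its special fibre is $X_0$.

\section{Proof of Theorem~\ref{thm:chow}}\label{sec:proofchow}

After a Veronese embedding of large degree, $\cV \subset \PP^{a-1}_R$ is
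cut out as a scheme by quadrics. Its diagonal copy in
$\PP^{a-1} \times \PP^{a-1}$ is then cut out by bilinear forms: the forms
$v_i\lambda_j-v_j\lambda_i$, together with bilinear forms that restrict to
the given quadrics on the diagonal. Since $\cV$ is flat over $R$, the
module of all bilinear forms vanishing on this copy is saturated. Let
$\Lambda$ be its annihilator, so that $\cV=V_\Lambda$. By appending zero
rows we may assume that $n$ is as large as Lemma~\ref{lem:lift} requires.

Let $X$ be as in Section~\ref{sec:lift}, and let $\rho$ be the
specialization map $\CH_0(X) \rightarrow \CH_0(X_0)$ followed by $\rho_0$.
The assertions about degrees follow from Proposition~\ref{prop:hom}.

Suppose $R$ is Henselian, and let $P$ be a closed point of $V$. By lifting
a regular system of parameters at $P$ we obtain a closed subscheme
$\mathcal{P} \subset \cV$, finite and flat over $R$, with special fibre
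$P$. Then $\pi^{-1}(\mathcal{P}_A) \subset \cX$ is finite and flat over
$A$. The cycle of its generic fibre specializes to $\pi^*[P_\kappa]$, so
its image under $\rho$ is $[P]$. Thus $\rho$ is surjective. \qed

\section{A Quartic Surface}\label{sec:quartic}

We now construct the variety to which the preceding sections will be
applied. In this section the indices $i$, $j$ run over $\Z/4\Z$. For
constants $c_0,\dots,c_3$ put $\ell_i(x)=\sum_j c_j x_{i+j}$, and let
$Y \subset \PP^3 \times \PP^3$ be given by the four bilinear equations
\begin{equation}\label{eqn:Y}
x_i\lambda_i=\ell_i(x)\lambda_{i+1}.
\end{equation}
Let $\tau$ be the automorphism of $Y$ that shifts the indices of $x$ and
$\lambda$ by $1$. Taking the determinant of \eqref{eqn:Y}, viewed as a
linear system in $\lambda$, gives the quartic surface
\begin{equation}\label{eqn:quartic}
x_0x_1x_2x_3=\ell_0\ell_1\ell_2\ell_3.
\end{equation}

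\begin{lem}\label{lem:Y}
There are $c_0,\dots,c_3$ in a finite field $\F_q$ of characteristic $2$
for which the quartic \eqref{eqn:quartic} is smooth and does not contain
$(1:1:1:1)$. For these values $Y$ projects isomorphically onto the
quartic, and $\tau$ has no fixed point on $Y(\overline{\F}_q)$.
\end{lem}
\begin{proof}
We first check that no minor of the circulant matrix $(c_{j-i})$ vanishes
identically in characteristic $2$. This is clear for minors of size $1$
and $4$. In a minor of size $2$ the two monomials are different, since no
entry is repeated in a row or column. Minors of size $3$ are, up to the
determinant, entries of the inverse matrix, and inversion is a bijection
on invertible circulants. Hence we can choose $c_j \in \overline{\F}_2$ so
that any four of the eight forms $x_i$, $\ell_i$ are independent. Let
$\Delta$ be the union of the eight planes, and consider
\[
x_0x_1x_2x_3=\mu\, \ell_0\ell_1\ell_2\ell_3, \qquad \mu \neq 0.
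\]
At a point of this surface lying on $\Delta$ both sides vanish, and at
most three of the eight forms do. Thus one side has exactly one vanishing
factor. Its differential is non-zero and is not cancelled by that of the
other side, so the point is smooth.

A singular point outside $\Delta$ is a zero of
$\eta=d\log (\prod x_i/\prod \ell_i)$. As a section of
$\Omega^1_{\PP^3}(\log \Delta)$, the form $\eta$ has residue $1$ along
each plane and so has no zero on $\Delta$. Its zero locus is a closed
subset of $\PP^3$ that misses a plane, hence is finite. For all but
finitely many $\mu$, therefore, the surface is smooth and avoids
$(1:1:1:1)$. We choose such a $\mu$ and replace $c_j$ by $\mu^{1/4}c_j$.

At a smooth point of the quartic the system \eqref{eqn:Y} has rank exactly
$3$, so the projection from $Y$ is an isomorphism. Finally, in
characteristic $2$ the only point of $\PP^3$ fixed by the cyclic shift is
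$(1:1:1:1)$.
\end{proof}

We fix such $c_j$ and twist $Y$ by a cyclic quartic extension. Choose a
number field with ring of integers $\OO$ and a prime $\fp$ with residue
field $\F_q$, and lift the $c_j$ to $\OO$. Let $\widetilde{R}$ be the
localization of $\OO[T_0,\dots,T_3]$ at the prime generated by $\fp$. Let
$\sigma$ be its automorphism $T_i \mapsto T_{i+1}$, and let $R$ be the
ring of invariants. Since $\sigma$ has order $4$ on the residue field,
$\widetilde{R}/R$ is a finite \'etale extension of discrete valuation
rings. The residue fields are
\[
E=\F_q(T_0,\dots,T_3), \qquad k=E^\sigma.
\]
Choose an $R$-basis $\epsilon_1,\dots,\epsilon_4$ of $\widetilde{R}$, and
make the invertible substitutions
\[
x_i=\sum_h \sigma^i(\epsilon_h)x^\prime_h, \qquad
\lambda_i=\sum_h \sigma^i(\epsilon_h)\lambda^\prime_h.
\]
The equations \eqref{eqn:Y} become the four conjugates of one bilinear
equation over $\widetilde{R}$. They are therefore equivalent to four
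bilinear equations over $R$, which define a subscheme
$\cV \subset \PP^3_R \times \PP^3_R$. Its special fibre $V/k$ satisfies
$V_E=Y_E$, and the $k$-points of $V$ are the $P \in Y(E)$ with
$\sigma(P)=\tau(P)$. As $V$ is smooth of codimension $4$, the proper
scheme $\cV$ is smooth over $R$ and its four equations are independent
over $k$. In the notation of Section~\ref{sec:pair},
\begin{equation}\label{eqn:sizes}
\cV=V_\Lambda, \qquad a=b=4, \qquad \rank \Lambda=12, \qquad n=15.
\end{equation}

\begin{lem}\label{lem:even}
Every closed point of $V$ has even degree. For every even $r \geq 0$ there
is a closed subscheme of $V$ that is \'etale of degree $r$ over $k$.
\end{lem}
\begin{proof}
Put $U_h=(\sigma-1)^hT_0$ for $0 \leq h \leq 4$. Then
$E=\F_q(U_0,\dots,U_3)$, $U_4=0$ and $\sigma(U_h)=U_h+U_{h+1}$. Give
$U_0,\dots,U_3$ positive increasing weights that are linearly independent
over $\Q$. The resulting monomial valuation on $E$ is preserved by
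$\sigma$. Its residue field is $\F_q$, on which $\sigma$ acts trivially.

A closed point of odd degree $l$ on $V$ would give an $E$-point $z$ of the
projective variety $\Sym^l Y$ with $\sigma(z)=\tau(z)$. Its reduction at
our valuation is a $\tau$-invariant effective zero-cycle of degree $l$
over $\overline{\F}_q$. This is impossible, as all orbits of $\tau$ have
size $2$ or $4$.

On the line $x_0=x_2$, $x_1=x_3$, equation \eqref{eqn:quartic} becomes
$(x_0x_1-\ell_0\ell_1)^2=0$, and this does not hold at $(1:1:1:1)$. So the
line meets the quartic in a non-empty $\tau$-stable set of at most two
geometric points. There are exactly two, since $\tau$ has no fixed point,
and they descend to an \'etale subscheme of degree $2$ on $V$. Now $V$ is
itself a smooth quartic surface over the infinite field $k$, so general
lines supply any number of further disjoint \'etale subschemes of degree
$4$.
\end{proof}

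\section{Points of Odd Degree on the Quartic}\label{sec:odd}

Let $m \geq 1$ be odd. Let $\cS$ be the quotient by the symmetric group of
the complement of the diagonals in $\cV^m$. It is smooth over $R$ with
geometrically integral fibres. Denote its special fibre by $S$, and let
$R_m$ be the local ring of $\cS$ at the generic point of $S$. This is a
discrete valuation ring dominating $R$, with residue field $k_m=k(S)$. By
construction $\cV$ has an effective zero-cycle of degree $m$ over
$\Frac R_m$. The aim of this section is the following result.

\begin{prop}\label{prop:odd}
The surface $V_{k_m}$ has no closed point of odd degree less than $m$.
\end{prop}

We write $H^i$ for geometric \'etale cohomology with coefficients in
$\overline{\Q}_3$. We use the following consequence of purity and of
Deligne's integrality theorem; see \cite{De} and \cite{Es}.

\begin{thms}[Deligne]
Let $W$ be a smooth, projective, geometrically integral variety over
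$\F_q$, and let $U \subset W$ be open and non-empty. The eigenvalues of
geometric Frobenius on the kernel of $H^i(W) \rightarrow H^i(U)$ are
algebraic integers divisible by $q$.
\end{thms}

For the rest of the section suppose that $V_{k_m}$ has a closed point $P$
of odd degree $l<m$. As $l$ is odd, $P$ is \'etale over $k_m$. Let
\[
W=\PP^4 \times Y^m,
\]
a variety over $\F_q$ whose function field $E(Y^m)=E(V^m)$ contains $k_m$.
Over this function field $P$ becomes an \'etale subscheme of $Y$ of degree
$l$. Let $\Gamma \subset W \times Y$ be its closure. The correspondence
$\Gamma$ is defined over $\F_q$ and is invariant under permutations of the
factors of $Y^m$. Since $H^1(Y)=0$, it acts on $\xi \in H^2(Y)$ by
\begin{equation}\label{eqn:theta}
\Gamma^*\xi=\gamma(\xi)+\sum_{i=1}^m \pr_i^*\theta(\xi) \in H^2(W).
\end{equation}
Here $\gamma : H^2(Y) \rightarrow H^2(\PP^4)$ and
$\theta : H^2(Y) \rightarrow H^2(Y)$ are linear maps that commute with
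Frobenius. Let $F$ be the $q$-power Frobenius endomorphism of $Y$. We
prove two lemmas about $\theta$, which will turn out to be incompatible.

\begin{lem}\label{lem:trace}
For every $r \geq 1$ the trace of $\theta \circ (F^*)^r$ on $H^2(Y)$ is an
odd integer.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:even} there is an \'etale subscheme $Z \subset V$ of
degree $m-1$. The rule $x \mapsto x+Z$ defines a $k$-morphism
$V \setminus Z \rightarrow S$. Use it to pull back the class of the
closure of $P$ in $S \times V$, and extend the result to a class
$\Gamma_0 \in \CH^2(V \times V)$.

Fix $E \subset \overline{k}$, and let $T \in \PP^4(\overline{k})$ be the
corresponding point. Let $z_2,\dots,z_m$ be the geometric points of $Z$.
Over $\overline{k}$, the restriction of $\Gamma_0$ to
$(Y \setminus Z) \times Y$ is the pull-back of $\Gamma$ along
$x \mapsto (T,x,z_2,\dots,z_m)$. Restriction from $Y$ to $Y \setminus Z$
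is injective on $H^0$ and $H^2$. Therefore $\Gamma_0^*$ acts as $l$ on
$H^0(Y)$ and as $\theta$ on $H^2(Y)$. On $H^4(Y)$ it acts as some integer
$l^\prime$.

As $F$ commutes with $\tau$, it descends to a $k$-endomorphism of $V$. The
pull-back of $\Gamma_0$ along $(F^r,\mathrm{id}) : V \rightarrow V \times V$
is a zero-cycle class on $V$. By the Lefschetz trace formula its degree is
\[
l+\tr\big(\theta \circ (F^*)^r\big)+l^\prime q^{2r}.
\]
This degree is even by Lemma~\ref{lem:even}, while $l$ is odd and $q$ is
even.
\end{proof}

Fix a prime $\mathfrak{P}$ above $2$ in the ring of all algebraic integers
of $\overline{\Q}_3$.

\begin{lem}\label{lem:unit}
Let $\alpha \notin \mathfrak{P}$ be an eigenvalue of $F^*$ on $H^2(Y)$.
Then $\theta$ vanishes on the generalized eigenspace of $\alpha$.
\end{lem}
\begin{proof}
Let $\xi$ belong to this generalized eigenspace; then so does
$\theta(\xi)$. Frobenius acts as $q$ on $H^2(\PP^4)$ and as $q^2$ on
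$H^4(Y)$. Hence $\gamma(\xi)=0$ and $\xi^2=\theta(\xi)^2=0$. From
\eqref{eqn:theta} we get
\begin{equation}\label{eqn:power}
(\Gamma^*\xi)^m=m! \prod_{i=1}^m \pr_i^*\theta(\xi).
\end{equation}
Let $U \subset W$ be a non-empty open set over which $\Gamma$ is finite
and \'etale. Over a suitable finite \'etale cover $U^\prime \rightarrow U$
it splits into the graphs of morphisms
$f_1,\dots,f_l : U^\prime \rightarrow Y$. On $U^\prime$ we have
$\Gamma^*\xi=f_1^*\xi+\cdots+f_l^*\xi$, a sum of $l$ commuting classes of
square zero. Since $m>l$, its $m$-th power vanishes on $U^\prime$. It
vanishes on $U$ too, because the coefficients have characteristic $0$.

The class \eqref{eqn:power} lies in the generalized eigenspace of
$\alpha^m$, and $\alpha^m$ is not divisible by $q$. By Deligne's theorem
the class is zero in $H^{2m}(W)$. The K\"unneth formula now gives
$\theta(\xi)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:odd}]
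Let $f(x)=\prod (x-\alpha)$, the product being over those eigenvalues of
$F^*$ on $H^2(Y)$ that lie in $\mathfrak{P}$, counted with multiplicity.
Let $\delta=\deg f$, so that $f(x) \equiv x^\delta \pmod{\mathfrak{P}}$.
By Lemma~\ref{lem:unit} we have $\theta \circ f(F^*)=0$. Compose this
identity with $F^*$ and take traces. The traces of $\theta \circ (F^*)^r$
for $r \geq 1$ are integers, so we find that
\[
\tr\big(\theta \circ (F^*)^{\delta+1}\big) \equiv 0 \pmod{\mathfrak{P}}.
\]
This contradicts Lemma~\ref{lem:trace}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proofmain}

Take $R$ and $\cV=V_\Lambda$ as in Section~\ref{sec:quartic}. By
\eqref{eqn:sizes}, appending zero rows gives any desired $n \geq 15$. Let
$K$, $Q_1$, $Q_2$ and $X$ be as in Section~\ref{sec:lift}. For odd $m$ put
\[
K_m=(\Frac R_m)(s,s^\prime,t).
\]
The fields $K$ and $K_m$ are finitely generated over $\Q$. The forms
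$Q_1$, $Q_2$ still satisfy Lemma~\ref{lem:lift} when $R$ is replaced by
$R_m$. So $X_{K_m}$ specializes to the scheme $X_0$ attached to $V_{k_m}$,
and we may apply Section~\ref{sec:hom} with $k_m$ in place of $k$.

Suppose $X_{K_m}$ has a closed point of degree $d$ with $4 \nmid d$. Its
specialization is an effective zero-cycle of degree $d$ on $X_0$. By
Lemma~\ref{lem:effective} the surface $V_{k_m}$ has a closed point of odd
degree at most $d/2$. Proposition~\ref{prop:odd} gives $d \geq 2m$.

Conversely, $\cV$ has an effective zero-cycle of degree $m$ over $K_m$.
Its pull-back under $\pi$ is an effective zero-cycle of degree $2m$ on
$\Sigma_{K_m} \subset X_{K_m}$. Some point in its support has degree not
divisible by $4$, and by the last paragraph that degree is $2m$. Hence
$d(X,K_m)=2m$.

All closed points of $X_{K_m}$ have even degree by
Proposition~\ref{prop:hom}, and a general plane section has degree $4$. So
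the index is $2$. Finally, given $N \geq 1$, choose $m$ with $2m>N+3$.
Then $X_{K_m}$ has a zero-cycle of degree $d \equiv 2 \pmod{4}$ with
$N \leq d \leq N+3$, but no effective zero-cycle of that degree. Thus $X$
has unbounded $\CH_0$. \qed

\section{Proof of Theorem~\ref{thm:forms}}\label{sec:proofforms}

We keep the notation of the previous section, with $n=15$. Introduce five
new coordinates $w,\lambda_1,\dots,\lambda_4$, and put
\[
\phi_0=w^2-\sum_{j=1}^4 t_j\lambda_j^2, \qquad s_0=s_1^\prime, \qquad
Q=Q_1, \qquad Q^\prime=s_0\phi_0.
\]
The forms $Q$ and $Q^\prime$ are non-degenerate over $K$, of dimensions
$16$ and $5$. We have just seen that $\Sigma_{K_m}$ has a closed point of
degree $2m$. Over its residue field $Q$ is isotropic by
Lemma~\ref{lem:lift}, and $Q^\prime$ is isotropic by
Lemma~\ref{lem:cover}. This proves (a).

Now let $\kappa=k_m(s,s^\prime,t)$. The reduction of $Q \perp Q^\prime$ to
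$\kappa$ is
\[
G=s_0\phi_0+s_1\phi_1+\cdots+s_4\phi_4.
\]
For (b) we need a variant of Lemma~\ref{lem:key}.

\begin{lem}\label{lem:plane}
Let $L \supseteq \kappa$ be a field with $c(L) \leq 1$, over which $G$ has
two linearly independent zeros $v_1$, $v_2$. Then $c(L)=1$ and
$V(L^*) \neq \emptyset$.
\end{lem}
\begin{proof}
For a vector $v=(M,y,w,\lambda)$ write
$\Phi(v)=(\phi_0(v),\dots,\phi_4(v))$. The map $\Phi$ is additive, and
$\Phi(\nu v)=\nu^2\Phi(v)$ for scalars $\nu$. Differentiating $G(v)=0$
gives a relation
\begin{equation}\label{eqn:rel}
\sum_{i=0}^4 \phi_i(v)\, ds_i \in \langle dt_1,\dots,dt_4 \rangle.
\end{equation}
Differentiating $\phi_0(v)=0$ gives $\sum_j \lambda_j^2\, dt_j=0$. Note
also that $\phi_0(v)=0$ and $\lambda=0$ together imply $w=0$.

Suppose first that $\Phi(v_1)=\Phi(v_2)=0$. If both vectors had $(M,y)=0$,
their $\lambda$-components would be independent, and we would have two
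independent relations between the $dt_j$. So one of them has
$(M,y) \neq 0$. By Lemma~\ref{lem:rank} we obtain $c(L)=1$ and
$\rank M=1$, so $M$ is a point of $V(L)$.

Suppose instead that $\Phi(v_2) \neq 0$, say. Then $c(L)=1$, and every
relation between the differentials of the variables is a multiple of the
relation \eqref{eqn:rel} for $v_2$. This has two consequences. The first
is that the $dt_j$ are independent in $\Omega_L$, so $\Phi$ has no
non-trivial zero over $L$. The second is that
$\Phi(v_1)=\mu\,\Phi(v_2)$ for some $\mu \in L$. The coordinates of
$\Phi(v_1)$ and $\Phi(v_2)$ lie in the subfield $L^2(t_1,\dots,t_4)$,
hence so does $\mu$. Thus
\[
L^\prime:=L(\sqrt{\mu}) \subseteq L(\sqrt{t_1},\dots,\sqrt{t_4})
\subseteq L^*.
\]
The vector $v=v_1+\sqrt{\mu}\,v_2$ is a non-trivial zero of $\Phi$ over
$L^\prime$, so $[L^\prime:L]=2$. By \eqref{eqn:degree} the $dt_j$ span a
space of dimension $3$ in $\Omega_{L^\prime}$.

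If the $(M,y)$-component of $v$ were zero then so would be that of $v_2$,
because $\sqrt{\mu} \notin L$. The equation $G(v_2)=0$ would then give
$\Phi(v_2)=0$, contrary to our assumption. So Lemma~\ref{lem:rank} applies
to this component over $L^\prime$. It shows that $\rank M=1$, and $M$ is a
point of $V(L^\prime)$.
\end{proof}

Suppose that $Q \perp Q^\prime$ has Witt index at least $2$ over an
extension of $K_m$ of degree $d$, where $4 \nmid d$. The planes on which
$Q \perp Q^\prime$ vanishes form a closed subscheme of the Grassmannian
over the valuation ring of $K_m$. Its generic fibre has an effective
zero-cycle of degree $d$, and therefore so does its special fibre. Let $L$
be the residue field of any point in the support of the latter cycle with
$4 \nmid [L:\kappa]$; there is at least one. By Lemmas~\ref{lem:mult}
and~\ref{lem:plane}, the degree $[L:\kappa]$ is twice the odd number
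$[L^*:\kappa^*]$, and $V(L^*) \neq \emptyset$. In particular $d$ is even.
Lemma~\ref{lem:transc} and Proposition~\ref{prop:odd} give
$d \geq [L:\kappa] \geq 2m$. This proves (b).

If $Q$ and $Q^\prime$ are both isotropic over a field, then
$Q \perp Q^\prime$ has Witt index at least $2$ there. This happens over an
extension of $K_m$ of degree $2m$ by (a), and also over a compositum of
two quadratic extensions. Together with (b), this shows that both
varieties in the last assertion of the theorem have index $2$ over $K_m$,
and have no effective zero-cycle of degree $d \equiv 2 \pmod{4}$ with
$d<2m$. As in Section~\ref{sec:proofmain}, they have unbounded $\CH_0$.
\qed

\end{document}
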